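\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Trivalent graphs and knots in even dimensions]{Trivalent graphs with ordered edges and homology of spaces of knots in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the top cohomology group of Kontsevich's even graph complex, i.e.\ the space of trivalent graphs with ordered edges modulo the IHX relation, is non-zero in every genus $4j+2$, $j\ge 1$. Its non-vanishing was known in finitely many cases only. It follows that $\pi_{4j}\Diff(S^4)\otimes\Q\ne0$ for all $j\ge1$, and that the Payne--Willwacher conjecture on the growth of the cohomology of moduli spaces of curves is true. We also embed the space of primitive invariants of order $i$ of classical knots into the space of cohomology classes of order $2i+1$ of the space of knots in $\R^n$, for any even $n\ge4$.
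\end{abstract}

\maketitle

\section{Introduction}

Let $\K_n$ be the space of non-compact knots in $\R^n$, i.e.\ of smooth embeddings $\R\to\R^n$ that are standard outside a compact set. Vassiliev's resolution of the discriminant \cite{V1} filters the cohomology of $\K_n$ by orders. Classes of order $i$ appear first in dimension $i(n-3)$, and up to a shift of dimensions they depend only on the parity of $n$. Over $\Q$ the corresponding spectral sequence degenerates at the first term, see \cite{LTV} for $n\ge4$ and \cite{Mo} for $n=3$. What remains is a combinatorial problem about graphs.

For odd $n$ the classes of dimension $i(n-3)$ correspond to finite-order knot invariants. They are functionals on uni-trivalent graphs, and Lie algebras supply such functionals in abundance \cite{BN}, \cite{K}. For even $n$ the graphs are the same, but their edges anticommute, and Lie algebras no longer apply. Vassiliev \cite{V2} calculated the classes of order $\le3$ for both parities and expected that some algebraic structure would produce classes of arbitrary orders.

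The basic case is that of graphs without legs. Denote by $\A_g$ the space of connected trivalent graphs of genus (first Betti number) $g$ with anticommuting edges, modulo the IHX relation. This is the top cohomology group of Kontsevich's even graph complex \cite{K} in genus $g$. The earlier results closest to ours are the following.

D.~Bar-Natan and B.~McKay \cite{BM} found by computer that for $g\le10$ the space $\A_g$ is one-dimensional if $g=3,6,10$ and is trivial otherwise. These calculations were continued by S.~Brun and T.~Willwacher \cite{BW}. As far as I know, it was an open question whether $\A_g\ne0$ for infinitely many $g$.

T.~Willwacher \cite{Wi} identified the {\it bottom} cohomology of the same complex with the Grothendieck--Teichm\"uller Lie algebra. M.~Borinsky \cite{Bo} showed that its total cohomology grows super-exponentially, by an Euler characteristic argument that does not locate the classes.

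V.~Turchin \cite{T} decomposed the homotopy of $\K_n$ according to the number of legs of graphs. The part of genus two was calculated in \cite{CCTW}.

T.~Watanabe \cite{W1} disproved the $4$-dimensional Smale conjecture by showing that the rank of $\pi_{g-2}\Diff(D^4,\partial)$ is at least $\dim\A_g$. The number of non-trivial homotopy groups detected in this way thus depends on the question above.

\medskip
The main result of this paper (Theorem 2 in \S\,4) answers this question:
\[
\A_{4j+2}\ne0\qquad\text{for all } j\ge1 .
\]
So the classes of genus $6$ and $10$ begin an infinite series. Two consequences are derived in \S\,6. First,
\[
\pi_{4j}\Diff(S^4)\otimes\Q\ne0\qquad\text{for all } j\ge1 .
\]
Second, the dimension of the group $H_c^{2g+k}(\M_g)$ of the moduli space of curves grows at least exponentially in $g$ for all but finitely many $k\ge 0$, as conjectured by S.~Payne and T.~Willwacher \cite{PW}.

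Our second result (Theorem 3 in \S\,5) carries classical knot invariants over to even dimensions. The space of primitive knot invariants of order $i$ embeds into the space of classes of order $2i+1$ of $\K_n$, $n$ even. In particular the number of independent primitive classes in the lowest dimension grows faster than any polynomial along odd orders.

The proof of the main result uses an analog of Bar-Natan's thickening of graphs to surfaces \cite{BN}, in which the boundary components anticommute. This calculus is known. It is associated with the queer Lie superalgebras, and it appears in Barannikov's work on twisted modular operads \cite{Ba} and in the theory of necklace Lie bialgebras \cite{S}, \cite{MW}. On closed trivalent graphs it gives zero. We therefore remove one vertex from the graph first, as P.~Vogel \cite{Vo} did for ordinary Jacobi diagrams. Then we count the surfaces with three boundary components, carrying $0$, $1$ and $2$ of the three free ends. This count can be evaluated in all genera, because attaching a tripod to the legs of a graph acts on surfaces as a differential operator with constant coefficients.

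The proof of the second result treats legs as a coefficient system on a closed graph. This point of view is due to Turchin and Willwacher \cite{TW}.

\medskip
{\sc Notation.} All vector spaces and cohomology groups are over $\Q$. The symmetric group is denoted by $\mathfrak S_k$.

\section{Diagrams with ordered edges}

A {\it diagram} is a finite set of vertices with three half-edges at each, in which some half-edges are joined in pairs. These pairs are the {\it edges}, and the remaining half-edges are the {\it legs}. We allow multiple edges and {\it tadpoles}, i.e.\ edges with both ends at one vertex. A diagram is {\it ordered} if its edges are linearly ordered and its legs are numbered by $1,\dots,k$.

Let $\D(k)$ be the vector space spanned by the isomorphism classes of ordered diagrams with $k$ legs, modulo two relations.

(a) A permutation of the edges multiplies the diagram by the sign of this permutation.

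(b) Let $e$ be an edge with distinct ends, and $a,b,c,d$ the four other half-edges at these ends. There are three ways to split $a,b,c,d$ into two pairs and attach them to the ends of $e$. The sum of the three resulting diagrams, with all numbers of edges and legs retained, is zero.

Let $\D_g(k)$ be the part spanned by connected diagrams of genus $g$. We put $\A_g=\D_g(0)$, and denote by $\PP_{g,k}$ the quotient of $\D_g(k)$ obtained by forgetting the numbers of the legs.

\medskip
{\sc Theorem 1} (see \cite{LTV}, \cite{T}, \cite{AT}). {\it For even $n\ge4$ and $i\ge2$, the space $\bigoplus_{g+k-1=i}\PP_{g,k}$ is a direct summand of $\pi_{i(n-3)}(\K_n)\otimes\Q$. It is dual to the space of primitive cohomology classes of order $i$ and dimension $i(n-3)$.}

\medskip
To control signs we use the following device, cf.\ \cite{CV}. A {\it marking} of an ordered diagram consists of an order of its vertices, an order of the three half-edges at each vertex, and a direction $e=(e^-,e^+)$ of each edge. It gives two lists of all half-edges. The first goes vertex by vertex. The second is
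\[
e_1^-,\,e_1^+,\ \dots,\ e_m^-,\,e_m^+,\ 1,\dots,k ,
\]
where $e_1,\dots,e_m$ are the edges. Let $\eps$ be the sign of the permutation relating the two lists.

The sign $\eps$ changes if we transpose two vertices, transpose two half-edges at a vertex, reverse an edge, or transpose the numbers of two legs. It does not change if we transpose two edges.

The three diagrams in (b) have {\it standard markings}. In the first diagram the ends of $e$ are the first two vertices and are written as
\begin{equation}\label{std}
(e^-,a,b),\qquad (e^+,c,d).
\end{equation}
The other two are obtained by permuting $a,b,c$ cyclically in (\ref{std}) and changing nothing else. A cycle of length $3$ is even, so these three markings have the same sign $\eps$.

\section{Cyclic words and their contractions}

\subsection{Contractions}
Our alphabet consists of a distinguished letter $x$ and arbitrarily many other letters. For a word $A$, denote by $(A)$ the corresponding cyclic word. The empty word is allowed. We extend this notation linearly and write $[A,B]=AB-BA$.

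Let $\CC$ be the {\it exterior} algebra generated by all cyclic words. In the monomials that we use, any letter other than $x$ occurs at most once. Put $p_k=(x^k)$, $k\ge0$, and let $\Lambda\subset\CC$ be the subalgebra generated by these elements. Note that $p_0$ is an odd generator like the others, and not a scalar.

For a polynomial $f(t_1,\dots,t_b)$ define $\{f\}\in\Lambda$ by linearity and the rule
\[
\{t_1^{k_1}\cdots t_b^{k_b}\}=p_{k_1}\cdots p_{k_b}.
\]
A transposition of two variables changes the sign of $\{f\}$.

On the monomials containing two letters $a,b\neq x$ we define the {\it contraction} $\xi_{ab}$ by
\[
\xi_{ab}\big((aA)(bB)\,M\big)=(AB)\,M,\qquad
\xi_{ab}\big((aAbB)\,M\big)=(A)(B)\,M .
\]
Clearly $\xi_{ba}=-\xi_{ab}$. Also, $\xi_{ab}$ anticommutes with the left multiplication by any cyclic word not containing $a$ or $b$.

Denote by $M|_{c\to A}$ the result of substituting $A$ for the letter $c$ in $M$. Substitutions commute with contractions of letters not involved in them, and
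\begin{equation}\label{subst}
\xi_{ab}\big((aA)\,M\big)=M|_{b\to A}\qquad\text{if $b$ occurs in $M$}.
\end{equation}

\medskip
{\sc Lemma 1.} {\it If $a,b,c,d$ are distinct, then $\xi_{ab}\xi_{cd}=-\xi_{cd}\xi_{ab}$.}

\medskip
{\it Proof.} If no cyclic word contains letters of both pairs $\{a,b\}$ and $\{c,d\}$, then we have two odd operators acting on different factors. Up to exchanging the two pairs, or the two letters of a pair, there are five other cases:
\[
\begin{array}{l|l|l}
\quad M & \xi_{cd}\,\xi_{ab}M & \xi_{ab}\,\xi_{cd}M\\ \hline
(aA)(bBcC)(dD) & (CABD) & -(ABDC)\\
(aAcB)(bCdD) & (BC)(DA) & (AD)(CB)\\
(aAcBbC)(dD) & -(BAD)(C) & (ADB)(C)\\
(aAcBdCbD) & (B)(CA)(D) & -(AC)(D)(B)\\
(aAcBbCdD) & (BADC) & -(ADCB)
\end{array}
\]
In each row the last two entries are opposite. \quad $\Box$

\subsection{The weight of a diagram}
Put
\[
\tau(a,b,c)=(abc)-(acb)=(a[b,c]).
\]
This element is skew-symmetric in $a,b,c$. Given an ordered diagram $D$, choose a marking and regard the half-edges as letters. Each vertex $v$ then gives an element $\tau_v$ of this form. If $v_1,\dots,v_N$ are the vertices and $e_1,\dots,e_m$ the edges, we put
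\[
\rho(D)=\eps\cdot\xi_{e_1^-e_1^+}\cdots\xi_{e_m^-e_m^+}\big(\tau_{v_1}\cdots\tau_{v_N}\big).
\]
The letters remaining in $\rho(D)$ are the legs $1,\dots,k$. Replacing all of them by $x$, we obtain the {\it weight} $w(D)\in\Lambda$.

\medskip
{\sc Lemma 2.} {\it 1. $\rho$ and $w$ are well-defined linear maps on $\D(k)$.

2. For $\sigma\in\mathfrak S_k$ we have $\rho(\sigma D)=\sgn(\sigma)\,\sigma\rho(D)$, and hence $w(\sigma D)=\sgn(\sigma)\,w(D)$.

3. Substituting the empty word for any one leg in $\rho(D)$ gives zero.

4. Let $D'$ be obtained from $D$ by adding a vertex $(a,b,c)$ and joining some of its half-edges to legs of $D$, the new edges preceding the old ones. Then $\rho(D')$ is obtained from $\pm\tau(a,b,c)\,\rho(D)$ by the contractions along the new edges. The sign depends only on how many vertices and legs $D$ has, and on the rule by which the legs are joined and renumbered.}

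\medskip
{\it Proof.} A transposition of two vertices, a transposition of two half-edges at a vertex, and a reversal of an edge each change the signs of both factors of $\rho(D)$. So $\rho(D)$ does not depend on the marking. Relation (a) holds by Lemma 1. To check (b), we may assume that $e$ is the last edge and use the standard markings. We have
\[
\xi_{e^-e^+}\big(\tau(e^-,a,b)\,\tau(e^+,c,d)\big)=([a,b][c,d])=([[a,b],c]\,d),
\]
and the cyclic sum over $a,b,c$ vanishes by the Jacobi identity. This proves statement 1.

Statement 2 follows from the behavior of $\eps$. Statement 3 holds because $\tau(a,b,c)$ vanishes if one of its letters is erased. For statement 4, extend a marking of $D$ by putting the new vertex first. Then move $\tau(a,b,c)$ past the contractions along the old edges. \quad $\Box$

\medskip
In particular, by (\ref{subst}), attaching a new vertex to a single leg amounts, up to sign, to substituting a commutator for this leg. We write $\operatorname{ad}(a)=[x,a]$.

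\medskip
{\sc Example 1.} The weight of the wheel with $k$ legs is
\[
\pm\,\xi_{aa'}\big((\operatorname{ad}^k(a)\,a')\big)=\pm\{(t_1-t_2)^k\}.
\]
For the triangle this is $\pm2(p_0p_3-3p_1p_2)$.

\subsection{Attaching a tripod}
Let $D$ be an ordered diagram with $k\ge3$ legs. Denote by $Y(D)$ the diagram obtained by joining a new vertex to the legs $1,2,3$. The three new edges come first, in this order, and the other legs keep their order. Put
\[
S(D)=\frac1{(k-3)!}\sum_{\sigma\in\mathfrak S_k}\sgn(\sigma)\,Y(\sigma D).
\]
Let $L$ be the even derivation of $\Lambda$ given by $Lp_k=k(k-1)(k-2)\,p_{k-3}$. In terms of polynomials,
\begin{equation}\label{L}
L\{f\}=\big\{(\partial_1^3+\dots+\partial_b^3)f\big\},\qquad \partial_i=\partial/\partial t_i .
\end{equation}

\medskip
{\sc Proposition 1.} {\it $w(S(D))=\pm L\,w(D)$, where the sign depends only on how many vertices and legs $D$ has.}

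\medskip
{\it Proof.} Let $\nabla_a$ be the sum of the contractions of the letter $a$ with all occurrences of $x$. More formally, $\nabla_a$ is the derivation $x\mapsto a'$, where $a'$ is a new letter, followed by $\xi_{aa'}$. By Lemma 1 the operators $\nabla_a,\nabla_b,\nabla_c$ anticommute. Put $M=w(D)$. By statements 2 and 4 of Lemma 2,
\[
\pm w(S(D))=\nabla_c\nabla_b\nabla_a\big(\tau(a,b,c)M\big)=2\,\nabla_c\nabla_b\nabla_a\big((abc)M\big).
\]

Let $\iota_k=\partial/\partial p_k$ be the left derivatives in $\Lambda$; they anticommute. First,
\[
\nabla_a\big((abc)M\big)=\sum_k k\,(bcx^{k-1})\,\iota_kM .
\]
Now apply $\nabla_b$. The occurrences of $x$ in $\iota_kM$ contribute
\[
\sum_{k,l}kl\,(cx^{k+l-2})\,\iota_l\iota_kM=0 .
\]
The occurrences in the first word give
\[
\nabla_b\nabla_a\big((abc)M\big)=\sum_k k\sum_{r+s=k-2}(cx^r)\,p_s\,\iota_kM .
\]

Finally apply $\nabla_c$. There are three kinds of occurrences of $x$.

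Those in $(cx^r)$ give the factor $\sum_{\alpha+\beta=r-1}p_\alpha p_\beta$, which is zero.

Those in $p_s$ give
\[
\sum_k k\sum_{s=0}^{k-2}s\,p_{k-3}\,\iota_kM=\tfrac12\,LM .
\]

Those in $\iota_kM$ give, by (\ref{subst}),
\[
\sum_{k,l\ge1}kl\,Q_{kl}\,\iota_l\iota_kM,\qquad\text{where } Q_{kl}=\sum_{s=0}^{k-2}p_s\,p_{k+l-3-s}.
\]
For $k>l$ we have $Q_{kl}-Q_{lk}=\sum_{s=l-1}^{k-2}p_s\,p_{k+l-3-s}$. The range of this sum is invariant under $s\mapsto k+l-3-s$, so the sum is zero. Thus $Q_{kl}$ is symmetric in $k$ and $l$, and the third contribution vanishes. \quad $\Box$

\section{Closed graphs of genus $4j+2$}

{\sc Theorem 2.} {\it For any $j\ge1$ the space $\A_{4j+2}$ is non-trivial.}

\medskip
{\sc Corollary 1.} {\it For any even $n\ge4$ and any $j\ge1$, the space $\K_n$ has a non-trivial rational homotopy class of order $4j+2$ and dimension $(4j+2)(n-3)$, represented by a diagram with only two legs.}

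\medskip
{\it Proof of Corollary 1.} Joining the two legs into an edge, placed first, defines a map $\PP_{g-1,2}\to\A_g$. It is surjective, since any graph of positive genus has a non-separating edge. It remains to apply Theorem 1. \quad $\Box$

\subsection{Removing a vertex}
Let $\Gamma$ be a connected ordered diagram of genus $g\ge3$ without legs and tadpoles, and $v$ a vertex of $\Gamma$. Permute the edges so that the three edges at $v$ come first. Then $\Gamma$ takes the form $Y(D)$, where $D$ is the diagram with three legs obtained by removing $v$. We put
\[
\phi(\Gamma,v)=\pm w(D),
\]
with the sign of the permutation used. By statements 1 and 2 of Lemma 2, this does not depend on the choice of the permutation.

If $\Gamma$ has a double edge, then $\phi(\Gamma,v)=0$ for all $v$. Indeed, the exchange of two parallel edges is an odd automorphism fixing all vertices.

\medskip
{\sc Lemma 3.} {\it $\phi(\Gamma,v)$ does not depend on $v$.}

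\medskip
{\it Proof.} We may assume that $\Gamma$ has no double edges, and it is enough to compare the two ends $v,v'$ of an edge $e$. Let $e_1,e_2$ be the other edges at $v$, and $e_3,e_4$ the other edges at $v'$. We may assume that the order of edges begins with $e,e_1,e_2,e_3,e_4$.

Removing both $v$ and $v'$, we get a diagram $T$ whose legs $1,2,3,4$ come from $e_1,e_2,e_3,e_4$. For distinct $j,k\in\{1,2,3,4\}$ put
\[
M_{jk}=\xi_{bk}\,\xi_{aj}\big(\tau(a,b,x)\,\rho(T)\big)\in\Lambda,
\]
where the two legs other than $j,k$ are replaced by $x$. Exchanging the names of $a$ and $b$ and using Lemma 1, we see that $M_{jk}=M_{kj}$.

By statement 4 of Lemma 2, $\phi(\Gamma,v)=\pm M_{34}$. Exchanging the roles of $v$ and $v'$ is an even permutation both of the edges of $\Gamma$ and of the legs of $T$. Hence $\phi(\Gamma,v')=\pm M_{12}$ {\it with the same sign}. So we need to prove that $M_{12}=M_{34}$.

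Fix $k$, and let $N$ be obtained from $\rho(T)$ by replacing the three other legs by $x$. It is a linear combination of monomials $(k\,x^l)\,M$ with $M\in\Lambda$. By (\ref{subst}), the sum $\sum_{j\ne k}M_{jk}$ is obtained from $N$ by applying first the derivation $x\mapsto[b,x]$ and then $\xi_{bk}$. This derivation kills $\Lambda$, and it sends $(k\,x^l)$ to $(b\,x^l\,k)-(b\,k\,x^l)$. The contraction $\xi_{bk}$ sends the latter element to $p_lp_0-p_0p_l=-2p_0p_l$. Therefore
\[
\sum_{j\ne k}M_{jk}=-2p_0\cdot N|_{k\to\text{empty word}}=0
\]
by statement 3 of Lemma 2. Add these equations for $k=1,2$ and subtract those for $k=3,4$. The result is $2M_{12}-2M_{34}=0$. \quad $\Box$

\medskip
Denote the common value by $\phi(\Gamma)$. If $\Gamma$ has a tadpole, put $\phi(\Gamma)=0$.

\medskip
{\sc Proposition 2.} {\it For $g\ge3$, $\phi$ is a well-defined linear map $\A_g\to\Lambda$.}

\medskip
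{\it Proof.} Relation (a) holds by construction. Consider a relation (b). If two of the half-edges $a,b,c,d$ form an edge, then one of the three graphs has a tadpole and the other two have a double edge, so all three values are zero. They are also all zero if there is a tadpole away from $e$.

In the remaining case none of the three graphs has a tadpole. They have $2g-2\ge4$ vertices, so we can choose a vertex $v$ that is not an end of $e$. Removing it, we get a relation (b) in $\D(3)$, on which $w$ vanishes. \quad $\Box$

\medskip
{\sc Example 2.} Removing a vertex from the complete graph with four vertices, we get the triangle. By Example 1, $\A_3\ne0$.

\subsection{The calculation}
Take the graph with two vertices joined by three edges. Attach $\lambda$ legs to the first edge and $\mu$ legs to the second, each at a new vertex. Order the resulting diagram arbitrarily and denote it by $\Theta_{\lambda,\mu}$.

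\medskip
{\sc Lemma 4.} {\it If $\lambda+\mu$ is even, then the part of $w(\Theta_{\lambda,\mu})$ that is cubic in the generators $p_k$ equals $\pm2\,\{(t_3-t_2)^\lambda(t_2-t_1)^\mu\}$.}

\medskip
{\it Proof.} Put $A=\operatorname{ad}^\lambda(a)$ and $B=\operatorname{ad}^\mu(b)$. Up to sign, $w(\Theta_{\lambda,\mu})$ is obtained by applying $\xi_{bb'}\xi_{aa'}$ to
\begin{multline*}
\xi_{cc'}\big((c[A,B])\,(c'[a',b'])\big)\\
=(ABa'b')+(BAb'a')-(ABb'a')-(BAa'b').
\end{multline*}
In the first two terms the pairs $a,a'$ and $b,b'$ interlace, so these terms contribute only to the linear part.

For the third term, note that
\[
\xi_{bb'}\xi_{aa'}\big((x^{r}a\,x^{r'}\,x^{s}b\,x^{s'}\,b'a')\big)=p_{s'}\,p_{r'+s}\,p_{r}.
\]
Expanding $A$ and $B$ by the binomial formula, we get
\[
\xi_{bb'}\xi_{aa'}\big((ABb'a')\big)=\{(t_3-t_2)^\lambda(t_2-t_1)^\mu\}.
\]
Now exchange the roles of $a$ and $b$ and use Lemma 1:
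\[
\xi_{bb'}\xi_{aa'}\big((BAa'b')\big)=-\{(t_3-t_2)^\mu(t_2-t_1)^\lambda\}.
\]
Transposing $t_1$ and $t_3$, we see that this is $(-1)^{\lambda+\mu}$ times the previous expression. \quad $\Box$

\medskip
{\it Proof of Theorem 2.} Put $m=2j-1$, $\lambda=m$, $\mu=2m+3$. Then $\lambda+\mu=3m+3$ is even. Consider the element
\[
X_j=Y\big(S^m(\Theta_{\lambda,\mu})\big).
\]
It is a linear combination of connected diagrams without legs and tadpoles. Each of the $m+1$ tripods raises the genus by $2$, so their genus is $2+2(m+1)=4j+2$. By Proposition 1,
\[
\phi(X_j)=w\big(S^m(\Theta_{\lambda,\mu})\big)=\pm L^m\,w(\Theta_{\lambda,\mu}).
\]

The operator $L$ preserves the degree in the generators $p_k$, so we can find the cubic part of $\phi(X_j)$ from Lemma 4 and formula (\ref{L}). On functions of $s=t_3-t_2$ and $t=t_2-t_1$ we have $\partial_1+\partial_2+\partial_3=0$, and hence
\[
\partial_1^3+\partial_2^3+\partial_3^3=3\,\partial_1\partial_2\partial_3=3\,\partial_s\partial_t(\partial_s-\partial_t).
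\]
Further,
\[
\big(3\,\partial_s\partial_t(\partial_s-\partial_t)\big)^m\,s^m\,t^{2m+3}=(-3)^m\,m!\,\frac{(2m+3)!}{6}\,t^3 .
\]
Finally, regarding $t^3$ as a polynomial in $t_1,t_2,t_3$, we have
\[
\{t^3\}=-3\,p_1p_2p_0+3\,p_2p_1p_0=-6\,p_0p_1p_2 .
\]
Thus the coefficient of $p_0p_1p_2$ in $\phi(X_j)$ equals $\pm\,2\cdot3^m\,m!\,(2m+3)!$. By Proposition 2, $X_j\ne0$ in $\A_{4j+2}$. \quad $\Box$

\medskip
{\sc Remark.} Putting the removed vertex back corresponds to one more application of $L$, which kills $p_0p_1p_2$. This is why the weight of the closed graph itself does not detect $X_j$.

\section{Classical knot invariants and knots in even dimensions}

A {\it Jacobi diagram} is a diagram with a cyclic order of the half-edges at each vertex. Reversing one of these orders changes the sign (the AS relation). The three diagrams obtained from (\ref{std}) by cyclic permutations of $a,b,c$ add up to zero (the IHX relation). Let $\B_{g,u}$ be the space of connected Jacobi diagrams of genus $g$ with $u$ unnumbered legs, modulo these relations.

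For $i\ge2$, the space of primitive invariants of order $i$ of knots in $\R^3$, modulo lower orders, is dual to the sum of the spaces $\B_{g,u}$ with $g,u\ge1$ and $g+u-1=i$, see \cite{BN}.

\medskip
{\sc Theorem 3.} {\it For any $g\ge1$ and $u\ge0$ with $(g,u)\ne(1,0)$ there is a surjective linear map $\pi:\PP_{g,\,g+2u}\to\B_{g,u}$.}

\medskip
{\sc Corollary 2.} {\it Let $n\ge4$ be even and $i\ge 2$. The space of primitive knot invariants of order $i$, modulo lower orders, embeds into the space of primitive cohomology classes of $\K_n$ of order $2i+1$ and dimension $(2i+1)(n-3)$. For any $c<\pi\sqrt{2/3}$ and all large $i$, the dimension of the latter space exceeds $e^{c\sqrt i}$.}

\medskip
{\it Proof of Corollary 2.} If $g+u-1=i$, then $g+(g+2u)-1=2i+1$. So the first assertion follows from Theorems 1 and 3. For primitive knot invariants the lower bound $e^{c\sqrt i}$ is due to Dasbach \cite{D}. \quad $\Box$

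\subsection{A change of signs}
We will construct a function $\pi_0(D,o)\in\B_{g,u}$. Its arguments are a connected Jacobi diagram $D$ of genus $g$ with $k=g+2u$ numbered legs, and an orientation $o$ of the space $H^1(D)$. It will have two properties.

(i) It changes sign if we reverse $o$, reverse the cyclic order at a vertex, or transpose the numbers of two legs.

(ii) It satisfies the IHX relation, where the spaces $H^1$ of the three diagrams are identified by contracting the edge $e$.

Such a function defines a map $\pi$ on $\PP_{g,k}$ as follows. A marking of an ordered diagram $D$ gives cyclic orders at the vertices. It also gives an orientation $o$, by means of the exact sequence
\begin{equation}\label{cochains}
0\to\Q\to\Q^{\text{vertices}}\to\Q^{\text{edges}}\to H^1(D)\to0 .
\end{equation}
This orientation is reversed if we transpose two vertices, transpose two edges, or reverse an edge. Put $\pi(D)=\eps\cdot\pi_0(D,o)$.

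By (i) and the properties of $\eps$, the element $\pi(D)$ depends neither on the marking nor on the numbers of the legs, and it satisfies relation (a). The three standard markings have equal signs $\eps$ and induce the same orientation after $e$ is contracted. So (ii) implies relation (b).

\subsection{Construction of $\pi_0$}
The diagram $D$ consists of a closed graph $\Gamma$ of genus $g$, its {\it core}, and of rooted trees growing from interior points of the edges of $\Gamma$. For $g\ge2$ the core is trivalent and inherits cyclic orders from $D$. For $g=1$ it is a circle, on which we choose one auxiliary bivalent vertex.

For a half-edge $h$ of $\Gamma$, let $\bar h$ be the other half of the same edge. Let $z_h\in H^1(\Gamma)$ be the class of this edge, directed from $h$ to $\bar h$. These classes generate $H^1(\Gamma)$, with the defining relations
\[
z_{\bar h}=-z_h,\qquad\sum_{h\text{ at }v}z_h=0\quad\text{for each vertex } v .
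\]
There is a standard map $\Sym^uH^1(\Gamma)\to\B_{g,u}$. For each factor $z_h$ we attach one leg to the edge of $h$, with the cyclic order (towards $h$, the leg, towards $\bar h$). The relations above hold by AS and IHX. The images of these maps, over all cores $\Gamma$, span $\B_{g,u}$. Indeed, a tree with two or more unnumbered legs gives zero by AS.

Introduce anticommuting variables $\theta_1,\dots,\theta_k$, one for each leg of $D$, and $\eta_h$, one for each half-edge of $\Gamma$. We consider polynomials in these variables with coefficients in $\Sym H^1(\Gamma)$. Put
\[
Q_h=\frac{\partial}{\partial\eta_h}+z_h\eta_h,\qquad\delta_h=\eta_h-\eta_{\bar h}.
\]
The operators $Q_h$ with different $h$ anticommute, and
\begin{equation}\label{Q}
\begin{gathered}
(Q_h+Q_{\bar h})\,\delta_h=0,\\
Q_h^{2l}\,\delta_h=z_h^l\,\delta_h,\qquad Q_h^{2l+1}\delta_h=z_h^l\,(1-z_h\eta_h\eta_{\bar h}).
\end{gathered}
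\end{equation}

Let $T_1,\dots,T_r$ be the trees that we meet on an edge of $\Gamma$, going from $h$ to $\bar h$. Using AS, make the cyclic order at each root equal to (towards $h$, the tree, towards $\bar h$). Read each tree as a Lie monomial in its legs: a vertex with the cyclic order (towards the root, $T'$, $T''$) stands for $[T',T'']$. Substituting the even operator $\theta_jQ_h$ for the leg $j$ in a Lie monomial $T$, we obtain an operator $T^h$. Put
\[
F_h=T_1^h\cdots T_r^h\,\delta_h .
\]
This element is odd.

By (\ref{Q}), $(T^h+T^{\bar h})\delta_h=0$ for any Lie monomial $T$. Hence
\[
F_h=(-1)^r\,T_r^{\bar h}\cdots T_1^{\bar h}\,\delta_h .
\]
The factor $(-1)^r$ is the sign that AS produces when $h$ is replaced by $\bar h$. Since $\delta_{\bar h}=-\delta_h$, the total effect of reversing the edge is a change of sign.

Choose an order $v_1,\dots,v_N$ of the vertices of $\Gamma$, and an order and directions of its edges. Let $F(D)$ be the product of the elements $F_h$ over all edges, in which each $\eta_h$ is then replaced by one odd variable $\eta_v$, where $v$ is the vertex of $h$. We multiply this product by $-1$ if the orientation of $H^1(\Gamma)=H^1(D)$, defined by our choices as in (\ref{cochains}), is opposite to $o$.

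Denote by $\langle G\rangle\in\Sym H^1(\Gamma)$ the coefficient of $\eta_{v_1}\cdots\eta_{v_N}\theta_1\cdots\theta_k$ in a polynomial $G$. Choose a vertex $v$ of $\Gamma$, and define $\pi_0(D,o)$ as the image of
\begin{equation}\label{pi0}
\langle\eta_v\,F(D)\rangle
\end{equation}
under the standard map. The expression (\ref{pi0}) does not depend on the orders and directions chosen, and it has property (i).

\subsection{Verification of the relations}
A {\it vertex relation} at a vertex $v'$ of $\Gamma$ is the sum of the diagrams obtained from a diagram $D_0$ by attaching the same tree $T$, next to $v'$, to each of the half-edges at $v'$ in turn. For a trivalent $v'$ this is an IHX relation. For the auxiliary vertex it says that this vertex can be moved past a tree.

Using vertex relations, we can free any spanning tree of $\Gamma$ from the attached trees, by pushing them outwards from one of its vertices. Diagrams having such a free spanning tree will be called {\it reduced}.

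\medskip
{\sc Lemma 5.} {\it For diagrams with any number of legs, $\langle F(D)\rangle=0$. The expression {\rm(\ref{pi0})} vanishes on vertex relations and does not depend on $v$.}

\medskip
{\it Proof.} When the variables $\eta_h$ at $v'$ are identified, the operator $\sum_{h\text{ at }v'}Q_h$ becomes $\partial/\partial\eta_{v'}$, because $\sum_{h\text{ at }v'} z_h=0$. Therefore the value of $F$ on a vertex relation is
\begin{equation}\label{vertex}
\theta_j\,\frac{\partial F(D_0)}{\partial\eta_{v'}}
\end{equation}
if $T$ is a single leg $j$, and is zero otherwise. It follows that $\langle F\rangle$ vanishes on vertex relations. So it is enough to prove the first assertion for reduced diagrams.

If $D$ is reduced, then $F(D)$ contains the product of the differences $\eta_{v'}-\eta_{v''}$ over the $N-1$ edges of a spanning tree. Hence in the remaining factors we may set all variables $\eta$ equal. By (\ref{Q}), these factors then no longer depend on $\eta$. Thus $F(D)$ has degree $N-1$ in the variables $\eta$, and $\langle F(D)\rangle=0$. We also see that $\eta_vF(D)$ does not depend on $v$ for reduced $D$.

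Now multiply (\ref{vertex}) by $\eta_v$ and take the coefficient $\langle\,\cdot\,\rangle$. For $v\ne v'$ we get zero. For $v=v'$ we get $\pm\langle F(D_0)\rangle$, which is zero by the first assertion. So (\ref{pi0}) vanishes on vertex relations. Its independence of $v$ then follows from the reduced case. \quad $\Box$

\medskip
{\it Proof of Theorem 3.} Let $D$ be reduced. By (\ref{Q}), the expression (\ref{pi0}) vanishes unless each of the $g$ edges outside the spanning tree carries an odd number of legs. If these numbers are $2l_1+1,\dots,2l_g+1$, and $z_1,\dots,z_g$ are the classes of the edges, then (\ref{pi0}) is a multiple of
\begin{equation}\label{mono}
z_1^{l_1}\cdots z_g^{l_g}.
\end{equation}
This monomial has degree $u$, so $\pi_0$ takes values in $\B_{g,u}$.

Let us check (ii). Contract the edge $e$ of an IHX relation. Among the half-edges at the resulting four-valent vertex, $0$, $2$, $3$ or $4$ belong to the core.

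If there are none, the relation is the Jacobi identity inside one of the trees. If there are two, it is the identity $T_1^hT_2^h-T_2^hT_1^h=[T_1,T_2]^h$. If there are three, it is a vertex relation, and Lemma 5 applies.

If there are four, then in all three diagrams $e$ is an edge of the core with distinct ends $v',v''$, carrying no trees. So $F(D)$ contains the factor $\eta_{v'}-\eta_{v''}$, and we may put $\eta_{v'}=\eta_{v''}$ in the other factors. Hence (\ref{pi0}) is the same element of $\Sym^uH^1$ for the three diagrams. We can express it through the classes of the edges other than $e$. Then its three images in $\B_{g,u}$ add up to zero by IHX.

Thus $\pi$ is well defined. If all trees of a reduced diagram are single legs, then (\ref{pi0}) equals the monomial (\ref{mono}) up to sign. These monomials span $\Sym^uH^1(\Gamma)$, and so $\pi$ is surjective. \quad $\Box$

\medskip
{\sc Example 3.} The knot invariant of order $2$ corresponds to the wheel with two legs, which spans $\B_{1,2}$. By Theorem 3, the wheel with five legs is a non-trivial class of order $5$ for even $n$.

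\section{Diffeomorphisms of spheres and moduli spaces of curves}

\subsection{Diffeomorphisms}
Watanabe's theorem (\cite{W1} for $d=4$, and \cite{W2} in general) states that for even $d\ge4$ and $g\ge2$, Kontsevich's characteristic classes define a surjection
\[
\pi_{(d-3)(g-1)}B\Diff(D^d,\partial)\otimes\R\ \longrightarrow\ \A_g\otimes\R .
\]
Recall also that $\Diff(S^d)\simeq O(d+1)\times\Diff(D^d,\partial)$. So Theorem 2 gives the following statement.

\medskip
{\sc Corollary 3.} {\it For any even $d\ge4$ and any $j\ge1$, the group $\pi_{(d-3)(4j+1)}B\Diff(D^d,\partial)\otimes\Q$ is non-trivial. In particular, $\pi_{4j}\Diff(S^4)\otimes\Q\ne0$ for all $j\ge1$.} \quad $\Box$

\subsection{Moduli spaces}
Let $\M_g$ be the moduli space of smooth curves of genus $g$. Consider the space $W=\bigoplus_{g\ge3}W_0H_c^*(\M_g)$ of compactly supported cohomology classes of weight zero, bigraded by degree and genus. We use three published results.

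1. The space $W$ is the cohomology of the even graph complex, the degree being the number of edges \cite{CGP}. In particular $W_0H_c^{3g-3}(\M_g)\simeq\A_g$.

2. The dimension of $W_0H_c^{2g}(\M_g)$ grows at least exponentially in $g$, see \cite{CGP}.

3. Let $V_g^k$ be the part of degree $k$ and genus $g$ of the graded symmetric power $\Sym^{10}W$. Payne and Willwacher \cite{PW} proved, using cohomology of weight $11$, that
\begin{equation}\label{pw}
\dim H_c^k(\M_g)\ \ge\ \dim V_{g-1}^{k-21}+\dim V_{g-2}^{k-22}.
\end{equation}

It is shown in \cite{PW} that $\dim H_c^{2g+k}(\M_g)$ grows at least exponentially in $g$ for each $k$ with $0\le k\le53$, $k\ne1,4,7,20,51$. It is conjectured there that the same holds for all but finitely many $k\ge0$.

\medskip
{\sc Corollary 4.} {\it For $g=4j+2$, $j\ge1$, the group $W_0H_c^{3g-3}(\M_g)$ is non-trivial. For every $k\ge51$, the dimension of $H_c^{2g+k}(\M_g)$ grows at least exponentially in $g$. Thus the Payne--Willwacher conjecture is true.}

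\medskip
{\it Proof.} The first assertion is Theorem 2. Call the difference (degree)\,$-$\,$2\cdot$(genus) the {\it height} of a class; it is additive under multiplication. The element $X_j\in W$ has height $4j-1$, and so its degree is odd. The element $X_0\in W_0H_c^6(\M_3)$ given by Example 2 has height $0$ and even degree.

Any integer $s\ge33$ is a sum of $r\le4$ distinct numbers $4j_1-1,\dots,4j_r-1$ with all $j_\nu\ge1$. Indeed, according to the residue of $s$ modulo $4$ we can take
\[
s,\qquad 3+(s-3),\qquad 3+7+(s-10),\qquad 3+7+11+(s-21).
\]
The algebra $\Sym W$ is free graded commutative, so the map
\[
W_0H_c^{2h}(\M_h)\to\Sym^{10}W,\qquad z\mapsto X_{j_1}\cdots X_{j_r}\,X_0^{\,9-r}\,z,
\]
is injective. Its image has height $s$, and its genus differs from $h$ by a constant depending only on $s$. Hence $\dim V_g^{2g+s}$ grows at least exponentially in $g$. By the second summand in (\ref{pw}), so does $\dim H_c^{2g+s+18}(\M_g)$. \quad $\Box$

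\section{Three problems}

Theorems 2 and 3 give lower bounds only, and the first two problems ask how sharp they are.

\medskip
{\sc Problem 1.} Is the map $\phi:\A_g\to\Lambda$ injective for all $g$? For $g\le10$ this follows from our calculations and the tables of \cite{BM}.

\medskip
{\sc Problem 2.} Describe the kernel of the map $\pi$ of Theorem 3.

\medskip
{\sc Problem 3.} Find the principal symbols, in the sense of \cite{V2}, of the cohomology classes dual to the classes of Corollary 1, as explicit cycles in the complexes of two-connected graphs.

\begin{thebibliography}{CCTW}

\bibitem[AT]{AT} G.~Arone, V.~Turchin, {\it Graph-complexes computing the rational homotopy of high dimensional analogues of spaces of long knots}, Ann. Inst. Fourier {\bf 65} (2015), 1--62.

\bibitem[Ba]{Ba} S.~Barannikov, {\it Modular operads and Batalin--Vilkovisky geometry}, Int. Math. Res. Not. (2007).

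\bibitem[BN]{BN} D.~Bar-Natan, {\it On the Vassiliev knot invariants}, Topology {\bf 34} (1995), 423--472.

\bibitem[BM]{BM} D.~Bar-Natan, B.~McKay, {\it Graph cohomology: an overview and some computations}, unpublished notes, 2001.

\bibitem[Bo]{Bo} M.~Borinsky, {\it On the Euler characteristic of the commutative graph complex and the top-weight cohomology of the moduli space of curves}, with an appendix by D.~Zagier, preprint, 2024.

\bibitem[BW]{BW} S.~Brun, T.~Willwacher, {\it Graph homology computations}, New York J. Math. {\bf 30} (2024).

\bibitem[CGP]{CGP} M.~Chan, S.~Galatius, S.~Payne, {\it Tropical curves, graph complexes, and top weight cohomology of $\M_g$}, J. Amer. Math. Soc. {\bf 34} (2021), 565--594.

\bibitem[CCTW]{CCTW} J.~Conant, J.~Costello, V.~Turchin, P.~Weed, {\it Two-loop part of the rational homotopy of spaces of long embeddings}, J. Knot Theory Ramifications {\bf 23} (2014).

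\bibitem[CV]{CV} J.~Conant, K.~Vogtmann, {\it On a theorem of Kontsevich}, Algebr. Geom. Topol. {\bf 3} (2003), 1167--1224.

\bibitem[D]{D} O.~Dasbach, {\it On the combinatorial structure of primitive Vassiliev invariants, III. A lower bound}, Commun. Contemp. Math. {\bf 2} (2000), 579--590.

\bibitem[K]{K} M.~Kontsevich, {\it Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994, 97--121.

\bibitem[LTV]{LTV} P.~Lambrechts, V.~Turchin, I.~Voli\'c, {\it The rational homology of spaces of long knots in codimension $>2$}, Geom. Topol. {\bf 14} (2010), 2151--2187.

\bibitem[MW]{MW} S.~Merkulov, T.~Willwacher, {\it Props of ribbon graphs, involutive Lie bialgebras and moduli spaces of curves}, arXiv:1511.07808.

\bibitem[Mo]{Mo} S.~Moriya, {\it Embedding calculus and Vassiliev spectral sequence}, arXiv:2509.23766.

\bibitem[PW]{PW} S.~Payne, T.~Willwacher, {\it Weight $11$ compactly supported cohomology of moduli spaces of curves}, Int. Math. Res. Not. (2024).

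\bibitem[S]{S} T.~Schedler, {\it A Hopf algebra quantizing a necklace Lie algebra canonically associated to a quiver}, Int. Math. Res. Not. (2005), 725--760.

\bibitem[T]{T} V.~Turchin, {\it Hodge-type decomposition in the homology of long knots}, J. Topol. {\bf 3} (2010), 487--534.

\bibitem[TW]{TW} V.~Turchin, T.~Willwacher, {\it Commutative hairy graphs and representations of $\mathrm{Out}(F_r)$}, J. Topol. {\bf 10} (2017), 386--411.

\bibitem[V1]{V1} V.~A.~Vassiliev, {\it Cohomology of knot spaces}, in: Theory of Singularities and its Applications, Adv. Soviet Math. {\bf 1}, AMS, 1990, 23--69.

\bibitem[V2]{V2} V.~A.~Vassiliev, {\it Topology of two-connected graphs and homology of spaces of knots}, preprint, 1997.

\bibitem[Vo]{Vo} P.~Vogel, {\it Algebraic structures on modules of diagrams}, J. Pure Appl. Algebra {\bf 215} (2011), 1292--1339.

\bibitem[W1]{W1} T.~Watanabe, {\it Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$}, arXiv:1812.02448.

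\bibitem[W2]{W2} T.~Watanabe, {\it Addendum to: Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$ (homological interpretation)}, arXiv:2109.01609.

\bibitem[Wi]{Wi} T.~Willwacher, {\it M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. {\bf 200} (2015), 671--760.

\end{thebibliography}

\end{document}
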